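\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection\,\Alph{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\KL}{\mathrm{KL}_k}
\DeclareMathOperator{\gr}{gr}
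\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{The solution space of the null-state equations\\ of an arbitrary $W$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Flores and Kleban showed that the null-state equations and Ward identities for $2N$ one-leg boundary operators have a solution space of Catalan dimension. Their system is the simplest case of a general one, defined for a simple Lie algebra $\g$, a nilpotent $f\in\g$, and a level $k$. The general system governs the genus-zero conformal blocks of the $W$-algebra $\W^k(\g,f)$ whose insertions are Drinfeld--Sokolov reductions of modules in the Kazhdan--Lusztig category.

We solve this system for every $\g$, every $f$, and every non-critical complex level outside an explicit discrete set of rational numbers. We prove that its solutions are naturally isomorphic, as a local system, to those of the Knizhnik--Zamolodchikov (KZ) system for the modules before reduction. For Weyl modules, the dimension is therefore the number of $\g$-invariants in a tensor product. The result covers the non-simply-laced types, non-semisimple categories, all levels with $k+h^\vee<0$, and the levels of all principal minimal models.

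The proof has two parts. First, we identify the system without its global Ward identities with a KZ system containing an extra nilpotent term. Second, we collapse all points at once and show that a solution leaves behind a nonzero one-point function. Away from the exceptional levels, only the vacuum has such a function.
\end{abstract}

\section{Introduction}\label{intro}

In the series \cite{fk1,fk2,fk3,fk4}, Flores and Kleban study the null-state partial differential equations (PDEs)
\begin{equation}\label{bpz}
\Bigg[\frac{\kappa}{4}\partial_i^2+\sum_{j\neq i}^{2N}\left(\frac{\partial_j}{x_j-x_i}-\frac{(6-\kappa)/2\kappa}{(x_j-x_i)^2}\right)\Bigg]F(\x)=0,\qquad i\in\{1,\ldots,2N\},
\end{equation}
together with the three Ward identities that express M\"obius covariance. These equations come from conformal field theory (CFT) \cite{bpz} and also govern multiple Schramm--Loewner evolution \cite{dub}. For $\kappa\in(0,8)$, Flores and Kleban prove that the solutions of power-law growth form a space whose dimension is the $N$th Catalan number. Their upper bound rests on the vanishing lemma of \cite{fk2}.

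The Catalan number counts the $\mathfrak{sl}_2$-invariants in $(\C^2)^{\otimes2N}$. Correspondingly, the Virasoro algebra is the Drinfeld--Sokolov reduction of affine $\mathfrak{sl}_2$, and the one-leg operator is the reduction of the Weyl module built on $\C^2$. Other Lie algebras give the $W$-algebras and their degenerate fields \cite{fl,ff,krw}. In this article, we determine the solution space in that generality. We begin by stating the problem.

Let $\g$ be a simple complex Lie algebra with dual Coxeter number $h^\vee$, lacing number $r\in\{1,2,3\}$, and Weyl vector $\rho$. We normalize the invariant form so that long roots have squared length two. We write $V_\mu$ for the simple module with dominant integral highest weight $\mu$, and $C_\mu:=(\mu,\mu+2\rho)$ for its Casimir eigenvalue. We fix a level $k\in\C$ with
\[
t:=k+h^\vee\neq0 .
\]
Let $E$ be a finite-dimensional $\Z$-graded $\g[\zeta]$-module, on which $\g\zeta^m$ lowers the degree by $m$. We call the induced level-$k$ module $P(E)$ of the affine algebra $\widehat\g$ \emph{standard}. If $E$ lies in degree zero, then $P(E)$ is a \emph{Weyl module}. The \emph{Kazhdan--Lusztig category} $\KL$ consists of the quotients of standard modules. It contains the simple quotient $L_k(\mu)$ of each $P(V_\mu)$.

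We also fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g$. Drinfeld--Sokolov reduction, recalled in section \ref{prelim}, sends $M\in\KL$ to a module $H(M)$ over the $W$-algebra $\W:=\W^k(\g,f)=H(P(\C))$. We denote the Virasoro field of $\W$ by $L$ and its vacuum by $\one$.

For distinct points $\x=(x_1,\ldots,x_n)\in\C^n$, let $\mathcal{O}$ be the ring of rational functions $u(z)$ whose finite poles lie among the $x_i$. Let $\deg u$ be the order of the pole of $u$ at infinity, which may be negative. If a vertex superalgebra acts on $n$ modules by fields $Y_i(a,z)=\sum_m a_{(m)}z^{-m-1}$, then we define an operator on their tensor product by
\[
a[u]:=\sum_{i=1}^n\Res_{z=x_i}u(z)\,Y_i(a,z-x_i)\,{\rm d}z,\qquad u\in\mathcal{O}.
\]
For $M_1,\ldots,M_n\in\KL$, we set $\bM:=\bigotimes_iM_i$ and $\bT:=\bigotimes_iH(M_i)$. Our unknown is a family of linear functionals $F_{\x}$ on $\bT$, holomorphic on a simply connected domain of configurations. It satisfies the Ward identities
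\begin{equation}\label{ward}
F_{\x}\circ a[u]=0\qquad\text{for $a\in\W$ quasi-primary of weight $\Delta>0$ and $\deg u\leq2\Delta-2$,}
\end{equation}
and the differential equations
\begin{equation}\label{flat}
\partial_iF_{\x}=F_{\x}\circ L_{-1}^{(i)},\qquad i\in\{1,\ldots,n\}.
\end{equation}
(A superscript $(i)$ indicates action on the $i$th factor.) The functionals that satisfy (\ref{ward}) at one configuration are the \emph{conformal blocks}, and we denote their space by $\cS_{\x}$. We denote the solution space of (\ref{ward}, \ref{flat}) by $\cS$, and we impose no growth condition on it.

Each null vector of a module $H(M_i)$ turns (\ref{ward}, \ref{flat}) into a null-state PDE. For $\g=\mathfrak{sl}_2$, $M_i=P(\C^2)$, and $\kappa=4t$, the value of $F_{\x}$ on the product of the primary states satisfies (\ref{bpz}) and the three Ward identities.

The affine algebra has conformal blocks of its own. We let $\cK_{\x}$ be the space of functionals $\varphi$ on $\bM$ with $\varphi\circ X[u]=0$ for $X\in\g$ and $\deg u\leq0$. We let $\cK$ be the space of families of such functionals that satisfy (\ref{flat}) with the Sugawara operator $L_{-1}$. For Weyl modules $M_i=P(V_i)$, this is the Knizhnik--Zamolodchikov (KZ) system \cite{kz,efk} on the invariant functionals of $V:=\bigotimes_iV_i$. Our goals are the following:
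\begin{enumerate}
\item Find the dimension of $\cS$.
\item Identify $\cS$ with $\cK$, including its dependence on $\x$ and hence its monodromy.
\item Locate the levels at which this identification can fail.
\end{enumerate}

Much is known for the Virasoro algebra. Kyt\"ol\"a and Peltola \cite{kp} construct solutions of the higher-order equations from a quantum group at irrational $\kappa$. Chen, Huang, and Wu \cite{chw} remove the growth condition from the Flores--Kleban theorem and extend it to $\kappa=8$. McRae and Yang \cite{my} relate the affine $\mathfrak{sl}_2$ and Virasoro tensor categories at admissible levels.

In higher rank, Lafay, Le, and Roussillon \cite{llr} construct solutions for $W_3$ at central charge two and relate them to the triple dimer model. Fusion rules for the minimal models go back to \cite{fkw}. An isomorphism between affine and $W$-algebra conformal blocks at generic level is predicted by Aganagic, Frenkel, and Okounkov \cite{afo} as part of the quantum Langlands correspondence. The closest result that we know is due to Creutzig, Dhillon, and Nakatsuka \cite{cdn}. They prove that $H$ is a braided tensor equivalence onto its image if $\g$ is simply laced and $k$ is irrational, a case in which $\KL$ is semisimple. Our theorem on conformal blocks needs neither restriction, and its proof does not use theirs.

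\subsection{Methodology}\label{method}

The argument of \cite{fk2} collapses one interval after another until a nonzero solution produces a two-point function that conformal covariance forbids. We follow the same plan, except that we collapse all points together, and algebra takes the place of estimates. What remains is a one-point function, so we make the following definition.

\begin{defn}
The \emph{exceptional set} $\Sigma=\Sigma(\g,f)$ consists of those $t\neq0$ for which $H(P(V_\mu))$ has a nonzero one-point block (a solution of (\ref{ward}) with $n=1$ and $x_1=0$) for some dominant $\mu\neq0$ in the root lattice.
\end{defn}

To control the collapse, we first weaken (\ref{ward}), asking only that the fields of $\W$ vanish at infinity. For Weyl modules and every $t\neq0$, we show that the weakened system is equivalent to
\begin{equation}\label{kzf}
t\,\partial_i\psi=\psi\circ\Bigg(\sum_{j\neq i}\frac{\Omega^{(ij)}}{x_i-x_j}-f^{(i)}\Bigg),\qquad\psi(\x)\in V^*,
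\end{equation}
where $\Omega\in\g\otimes\g$ is the Casimir tensor. Because $f$ lowers the eigenvalue of $h$, the component of $\psi$ on the lowest eigenspace where it is nonzero solves the ordinary KZ system. We then prove that this leading component is a one-point block if $\psi$ satisfies all of (\ref{ward}). For $t\notin\Sigma$, it must therefore be $\g$-invariant. This embeds $\cS$ into $\cK$. Surjectivity follows from the spectrum of the dilation operator at irrational $t$, and from a limit at the other levels.

The case $\g=\mathfrak{sl}_2$, $V=\C^2\otimes\C^2$ illustrates the mechanism. With $x=x_1-x_2$, a solution of (\ref{kzf}) is
\[
\psi(v_-\otimes v_-)=0,\qquad\psi(v_-\otimes v_+)=-\psi(v_+\otimes v_-)=(2-t)\,x^{-3/2t},\qquad\psi(v_+\otimes v_+)=x^{1-3/2t}.
\]
The last component is the familiar solution $x^{1-6/\kappa}$ of (\ref{bpz}). The leading component is the invariant KZ solution unless $t=2$. This value is the endpoint $\kappa=8$ of the range in \cite{fk2}.

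Several ingredients have precedents. A reduction of the $\mathfrak{sl}_2$ KZ system to null-state equations appears in \cite{fgpp}. Equation (\ref{kzf}) with a semisimple element in place of $f$ is studied in \cite{fmtv}, and the use of a principal nilpotent there is suggested by the work \cite{ffr} on the Gaudin model. The finite-dimensional quotient in lemma \ref{kzlem} is of the kind introduced in \cite{nahm}. The filtration in lemma \ref{collapselem} is modeled on that of \cite{floktev}. At a single point, Arakawa \cite{ara15,ara15b} has shown that reduction commutes with related quotients.

We call $M_1,\ldots,M_n$ \emph{neutral} if all $\g$-weights of $\bM$ lie in the root lattice. For (\ref{bpz}), this says that the number of points is even. Our main result is as follows.

\begin{theorem}\label{main}
Suppose that $t\in\C\setminus\{0\}$ and that $M_1,\ldots,M_n\in\KL$ are neutral. If $t\notin\Sigma$, then $\cS\cong\cK$. This isomorphism is natural in each $M_i$ and comes from an isomorphism of algebraic vector bundles with flat connection. In particular, for Weyl modules $M_i=P(V_i)$,
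\begin{equation}\label{dim}
\dim\cS=\dim\,(V_1\otimes\dotsm\otimes V_n)^{\g}.
\end{equation}
For $t\in\Sigma$, the left side of (\ref{dim}) is at least the right side. The exceptional set has these properties:
\begin{enumerate}
\item\label{s1} Each $t\in\Sigma$ equals $C_\mu/2j$, where $\mu\neq0$ is a dominant weight in the root lattice and $j>0$ is the spin of a simple $(e,h,f)$-submodule of $V_\mu$. Thus $\Sigma$ consists of rational numbers greater than $1/r$, and it has finitely many points in each bounded interval.
\item\label{s2} If $f$ is principal and $t\in\Sigma$, then $2mt/(\alpha,\alpha)\in\Z$ for some positive root $\alpha$ and some integer $m$ with $1\leq m\leq\hgt\alpha$.
\end{enumerate}
\end{theorem}

By the definition of $\Sigma$, (\ref{dim}) fails for some module at every $t\in\Sigma$, so the hypothesis on $t$ is necessary. For $\mathfrak{sl}_2$, property \ref{s1} leaves only $\kappa\in\{8,12,16,\ldots\}$. For the $W_N$ algebra, properties \ref{s1} and \ref{s2} leave only rational $t>1$ with denominator less than $N$.

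\subsection{Organization}

Section \ref{prelim} lists the facts that we take from the literature and proves five lemmas. Section \ref{onepoint} describes the reduction of a single standard module. Section \ref{several} derives (\ref{kzf}) and carries out the collapse, both at every $t\neq0$. Section \ref{exceptional} proves the two properties of $\Sigma$. In section \ref{proof}, we combine these results to prove theorem \ref{main}, and we record some consequences.

\section{Preliminary results}\label{prelim}

We use the reduction of \cite{krw,kw}. Let $\g=\bigoplus_j\g_j$ be the eigenspace decomposition of $\operatorname{ad}h/2$, so that $f\in\g_{-1}$. Choose a basis $e_\alpha\in\g_{j_\alpha}$ of $\g_{>0}$, with structure constants $N_{\alpha\beta}^\gamma$. Let $\Lambda$ be the vertex superalgebra freely generated by odd fields $b_\alpha,c^\alpha$ and, for $j_\alpha=1/2$, even fields $\sigma_\alpha$. (We put $\sigma_\alpha=0$ otherwise.) The singular operator products are
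\[
b_\alpha(z)c^\beta(w)\sim\frac{\delta_\alpha^\beta}{z-w},\qquad\sigma_\alpha(z)\sigma_\beta(w)\sim\frac{(f,[e_\alpha,e_\beta])}{z-w}.
\]
The space $\mathscr{C}(M):=M\otimes\Lambda$ is a module over the vertex superalgebra $\mathscr{C}:=\mathscr{C}(P(\C))$. It is a complex, with $c^\alpha$ in degree $1$, $b_\alpha$ in degree $-1$, and differential $Q:=D_{(0)}$, where
\begin{equation}\label{brst}
D:=\sum_\alpha(\widetilde e_\alpha+\sigma_\alpha)\,c^\alpha-\frac12\sum_{\alpha,\beta,\gamma}N_{\alpha\beta}^\gamma\,b_\gamma c^\alpha c^\beta,\qquad\widetilde X:=X+(f,X)\one\quad(X\in\g).
\end{equation}
Products of fields are normally ordered. By definition, $H(M)$ is the cohomology of $\mathscr{C}(M)$ in degree zero. We use the following known facts.

\begin{enumerate}
\item[(F1)] \cite{krw,kw} The field $L$ is the class of the sum of the Sugawara field, $\partial h/2$, and a Virasoro field of $\Lambda$. We have $\W=\C\one\oplus\W_+$, where $\W_+$ has weights in $\{1,\frac32,2,\ldots\}$, and $L_1$ annihilates the fields of weight one. Hence $\W_+$ is spanned by quasi-primary fields and their derivatives.

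\item[(F2)] \cite{ara15} If $M$ is in $\KL$, or is a submodule of such a module, then $\mathscr{C}(M)$ has cohomology only in degree zero. Hence $H$ is exact on these modules.

\item[(F3)] \cite{kw} There are fields $J^X$, $X\in\g$, each equal to $X$ plus a combination of the products $b_\alpha c^\beta$, with the following properties. The fields
\[
J^X\ \ (X\in\g_{-j},\ j\geq0),\qquad c^\alpha,\qquad\sigma_\alpha
\]
have the positive weights $1+j$, $j_\alpha$, and $1/2$, and they freely generate a $Q$-stable subalgebra $B\subset\mathscr{C}$. We call them \emph{generators}. Their singular operator products contain only generators and $\one$. Up to products of two generators and multiples of the $\partial c^\alpha$, we have
\begin{equation}\label{linear}
QJ^X\equiv\sum_\alpha([f,X],e_\alpha)\,c^\alpha,\qquad Q\sigma_\beta\equiv\sum_\alpha(f,[e_\alpha,e_\beta])\,c^\alpha,\qquad Qc^\alpha\equiv0 .
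\end{equation}

\item[(F4)] The $B$-submodule $B(E)\subset\mathscr{C}(P(E))$ generated by $E\otimes\one$ is free over the negative modes of the generators, and it is a subcomplex with the same cohomology as $\mathscr{C}(P(E))$. This is proved for $E=\C$ in \cite{kw,fbz}, and the proof applies to every $E$ (compare \cite{af}). Indeed, the negative modes of $b_\alpha$ and $Qb_\alpha=J^{e_\alpha}+(f,e_\alpha)\one+\sigma_\alpha$ span a contractible differential graded Lie algebra. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $\mathscr{C}(P(E))$ is the tensor product of its enveloping algebra with $B(E)$.
\end{enumerate}

The complex $B(E)$ has no terms of negative degree. Thus, we identify $H(P(E))$ with the kernel $T(E)$ of $Q$ on its degree-zero part. In particular, $\W\subset B$.

\subsection{Results involving one point}\label{onepoint}

We give a vector of $E$ with degree $l$ and $h$-eigenvalue $2j$ the \emph{weight} $l-j$. The mode $a_{(m)}$ of a field of weight $\Delta$ adds $\Delta-1-m$ to the weight. The weight spaces of $B(E)$ are then finite-dimensional and $Q$-stable, and the weights are bounded below. By (F1),
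\begin{equation}\label{L0}
L_0=d+\frac{C_\mu}{2t}\qquad\text{on the part of $T(V_\mu)$ with weight $d$.}
\end{equation}
A \emph{monomial} of \emph{length} $p$ is a vector $A^1_{(-m_1)}\dotsm A^p_{(-m_p)}v$, with generators $A^l$, integers $m_l\geq1$, and $v\in E$. The next lemma is essentially known \cite{ara15,af}. We include its proof because we need this particular form.

\begin{lem}\label{onelem}
The complex $B(E)$ has cohomology only in degree zero, and the dimensions of the weight spaces of $T(E)$ do not depend on $t$. Furthermore, there is a weight-preserving linear map $v\mapsto\tau_v$ from $E$ to $T(E)$ such that
\begin{enumerate}
\item $\tau_v-v$ is a combination of monomials of positive length, and
\item the vectors $\tau_v$ and $a_{(-1)}\tau_v$, with $v\in E$ and $a\in\W_+$, span $T(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
We call $\sum_l(m_l-1)$ the \emph{depth} of a monomial, and we filter $B(E)$ by the spans of the monomials of depth at least a given number. By (F3), a mode $A_{(m)}$ changes the depth by at least $-m-1$, and by at least $-m$ if $m\geq0$. Also, exchanging two negative modes changes a monomial only by terms of greater depth. Hence the associated graded space is $S\otimes E$, where $S$ is the supersymmetric algebra on the negative modes of the generators. For $a\in B$, the operator $a_{(-1)}$ induces multiplication by the symbol of $a$ in $S$, because all other terms of its normally ordered expansion contain a non-negative mode.

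We have $[Q,A_{(m)}]=(QA)_{(m)}$ and $Qv=\sum_\alpha\sum_{m\geq0}c^\alpha_{(-1-m)}(e_\alpha)_{(m)}v$ for $v\in E$. Thus $Q$ preserves the filtration. The terms $\partial c^\alpha$ in (F3) raise the depth, so $Q$ induces $Q_0+Q_1$ on $S\otimes E$. Here, $Q_1$ raises the length by one, and $Q_0$ is the derivation of $S$ given on each mode by the right sides of (\ref{linear}).

The first map in (\ref{linear}) sends $\g_{\leq0}$ onto the dual of $\g_{\geq1}$, and its kernel is the centralizer $\g^f$. The second is an isomorphism from $\g_{1/2}$ to its dual. Therefore $Q_0$ is a Koszul differential, and its cohomology is $S^f\otimes E$, in degree zero, where $S^f$ is the polynomial algebra on the $J^X_{(-m)}$ with $X\in\g^f$ and $m\geq1$.

Now we order the monomials first by depth and then by length. On each weight space, this gives a finite filtration whose associated graded differential is $Q_0$. Hence $Q$ has cohomology only in degree zero, and the lowest terms of the elements of $T(E)$ span $S^f\otimes E$. This space does not depend on $t$. We choose $\tau_v$ with lowest term $v$, which gives item 1. The case $E=\C$ shows that the lowest terms of the fields of $\W$ span $S^f$. The lowest term of $a_{(-1)}\tau_v$ is that of $a$ times $v$, so item 2 follows.
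\end{proof}

\subsection{Results involving several points}\label{several}

We first record the rules for the operators $a[u]$. The scalar $\one[u]$ is the coefficient of $z^{-1}$ in the expansion of $u$ at infinity. The commutator and translation formulas of a vertex superalgebra give
\begin{equation}\label{comm}
\big[a_1[u_1],a_2[u_2]\big]=\sum_{l\geq0}\frac1{l!}\,(a_{1(l)}a_2)\big[u_2\,\partial_z^lu_1\big],\qquad(\partial a)[u]=-a[\partial_zu].
\end{equation}
For normally ordered products, we extend the sequence $x_1,\ldots,x_n$ periodically and set
\[
q_s(z):=\prod_{l=1}^s(z-x_l),\qquad p_s(z):=\frac1{q_{s+1}(z)},\qquad s\geq0 .
\]
These functions form a basis of $\mathcal{O}$, with $\deg q_s=s$ and $\deg p_s=-s-1$. We claim that
\begin{equation}\label{normal}
(a_{1(-1)}a_2)[u]=\sum_{s\geq0}\Big(a_1[p_s]\,a_2[uq_s]\pm a_2[up_s]\,a_1[q_s]\Big),
\end{equation}
with the minus sign if both fields are odd. The sum is finite on each vector because $q_s$ vanishes to increasing order at every $x_i$. To verify (\ref{normal}), we use the identity
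\[
\frac1{z-w}=\sum_{s<l}p_s(z)q_s(w)+\frac{q_l(w)}{q_l(z)(z-w)} .
\]
For large $l$, the remainder contributes nothing on a given vector. The two sums in (\ref{normal}) are thus the double residues of $u(w)a_1(z)a_2(w)/(z-w)$, taken in the two orders and with opposite signs. The terms with $z$ and $w$ at different points cancel. Those at the same point give the usual formula for the normally ordered product.

Finally, we set $\nabla_i:=\partial_i+L_{-1}^{(i)}$. If $u$ also depends on $\x$, then
\begin{equation}\label{nabla}
\big[\nabla_i,a[u]\big]=a[\partial_iu].
\end{equation}
This is why each space of functionals in this article carries the flat connection (\ref{flat}); see \cite{fbz}.

\begin{defn}
We let $\m$ be the span of the operators $a[u]$ with $a\in\W_+$ and $\deg u\leq-1$, and we let $\cR_{\x}$ be the space of functionals on $\bT$ that vanish on $\m\bT$. We let $\cA_{\x}$ be the space of functionals $\varphi$ on $\bM$ with $\varphi\circ\widetilde X[u]=0$ for $X\in\g$ and $\deg u\leq-1$.
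\end{defn}

The space $\cR_{\x}$ describes the weakened system of section \ref{method}. A single Ward identity separates it from $\cS_{\x}$.

\begin{lem}\label{wardlem}
We have $F\in\cS_{\x}$ if and only if $F\in\cR_{\x}$ and $F\circ L[z^2]=0$. In particular, the coefficient of $\one$ is a one-point block of $\W$.
\end{lem}

\begin{proof}
The two conditions are necessary by (F1) and (\ref{comm}). For the converse, let $a$ be quasi-primary of weight $\Delta>0$. Equation (\ref{comm}) gives
\[
\big[L[z^2],a[u]\big]=a\big[2(\Delta-1)zu-z^2\partial_zu\big].
\]
If $\deg u=m<2\Delta-2$, then the function on the right has degree exactly $m+1$. Thus (\ref{ward}) follows by induction on $\deg u$, starting from $\deg u\leq-1$. The last claim holds because $L_1$ annihilates the fields of weight one.
\end{proof}

By the PBW theorem, there is a unique functional $\eta_{\x}$ on $\Lambda^{\otimes n}$ that equals one on the vacuum and vanishes on the images of $b_\alpha[u]$, $c^\alpha[u]$, and $\sigma_\alpha[u]$ for $\deg u\leq-1$. We set $\bC:=\bM\otimes\Lambda^{\otimes n}$. This is a complex with differential $Q=D[1]$ and cohomology $\bT$.

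\begin{lem}\label{kzlem}
Suppose that $t\neq0$ and $M_1,\ldots,M_n\in\KL$. For $\varphi\in\cA_{\x}$, the functional $\varphi\otimes\eta_{\x}$ vanishes on $Q\bC$ and induces an element of $\cR_{\x}$. The resulting map $\cA_{\x}\to\cR_{\x}$ is an isomorphism of finite-dimensional spaces. It is natural in the $M_i$ and respects (\ref{flat}). For Weyl modules, it converts (\ref{flat}) into (\ref{kzf}).
\end{lem}

\begin{proof}
We divide the proof into four parts.
\begin{enumerate}
\item \emph{The map is defined.} Let $I_l$ be the space of $a\in\mathscr{C}$ such that $(\varphi\otimes\eta_{\x})\circ a[u]=0$ whenever $\deg u\leq l-2$. These spaces decrease with $l$. We have $\one\in I_0$, and $\widetilde X,b_\alpha,c^\alpha,\sigma_\alpha\in I_1$. Equation (\ref{comm}) gives $\partial I_l\subset I_{l+1}$, and (\ref{normal}) gives $a_{1(-1)}a_2\in I_{l+1}$ for $a_1\in I_1$ and $a_2\in I_l$.

By (\ref{brst}), it follows that $D\in I_2$, so $\varphi\otimes\eta_{\x}$ vanishes on $Q\bC$. Because $\widetilde X=X$ for $X\in\g_{\leq0}$, it also follows that each generator of $B$ is in $I_1$. Hence so is each element of $B$ with positive weight. In particular, the induced functional on $\bT$ vanishes on $\m\bT$.

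\item \emph{Standard modules.} Let $M_i=P(E_i)$, $E:=\bigotimes_iE_i$, and $\bB:=\bigotimes_iB(E_i)\supset\bT$. By partial fractions and the PBW theorem, $\bM$ is freely generated from $E$ by the Lie algebra of the $X[u]$ with $\deg u\leq-1$. The map $X[u]\mapsto-(f,X)\one[u]$ is a character of this Lie algebra, since $\one[u]=0$ for $\deg u\leq-2$. Therefore $\varphi\mapsto\psi:=\varphi|_E$ identifies $\cA_{\x}$ with $E^*$. We may write
\[
\varphi\otimes\eta_{\x}=\psi\circ\Pi ,
\]
where the projection $\Pi:\bC\to E$ is rational in $\x$. We must show that $\Pi$ induces an isomorphism $\bT/\m\bT\to E$.

For any field $a$ and $m\geq1$, we have
\begin{equation}\label{move}
a_{(-m)}^{(i)}=a\big[(z-x_i)^{-m}\big]-\big(\text{non-negative modes of $a$ at the other points}\big).
\end{equation}
The last modes add strictly less weight than $a_{(-m)}$ does. We apply (\ref{move}) with $a\in\W_+$, use item 2 of lemma \ref{onelem}, and argue by induction on the total weight. This shows that the vectors $\tau_{v_1}\otimes\dotsm\otimes\tau_{v_n}$ span $\bT/\m\bT$.

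Next, we apply (\ref{move}) to the generators of $B$ and use part 1. The same induction shows that $\Pi$ sends a product of monomials, not all of length zero, to a sum of vectors of strictly smaller weight. By item 1 of lemma \ref{onelem},
\[
\Pi(\tau_{v_1}\otimes\dotsm\otimes\tau_{v_n})=v_1\otimes\dotsm\otimes v_n+(\text{terms of smaller weight}).
\]
Hence $\Pi:\bT/\m\bT\to E$ is onto. The domain has dimension at most $\dim E$, so the map is bijective.

\item \emph{General modules.} Write $M_i=P_i/K_i$ with $P_i$ standard. The Sugawara operator $L_0$ is locally finite on $P_i$, so its generalized eigenspaces grade $K_i$. Thus $K_i$ is the directed union of the images of maps $P'\to P_i$ from standard modules. By (F2), $H(M_i)$ is the quotient of $H(P_i)$ by the images of these $H(P')$.

It follows that, for both $\cA_{\x}$ and $\cR_{\x}$, the space attached to $(M_1,\ldots,M_n)$ is the subspace of that attached to $(P_1,\ldots,P_n)$ on which every pullback to $(P_1,\ldots,P',\ldots,P_n)$ vanishes. Our map commutes with pullbacks, so part 2 shows that it is bijective.

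\item \emph{The connection.} By (\ref{nabla}), $\nabla_i$ preserves the kernel of $\eta_{\x}$, and it annihilates the vacuum. Hence $\eta_{\x}$ satisfies (\ref{flat}). By (F1), $L_{-1}$ is the sum of the Sugawara operator and the translation operator of $\Lambda$, so our map respects (\ref{flat}).

For Weyl modules and $v\in V$, we have $tL_{-1}^{(i)}v=\sum_l(X^l)^{(i)}_{(-1)}X_l^{(i)}v$, with $X_l,X^l$ dual bases of $\g$. By (\ref{move}) and the definition of $\cA_{\x}$,
\begin{equation}\label{Lminus}
t\,\Pi\big(L_{-1}^{(i)}v\big)=\sum_{j\neq i}\frac{\Omega^{(ij)}v}{x_i-x_j}-f^{(i)}v .
\end{equation}
This is (\ref{kzf}).\qedhere
\end{enumerate}
\end{proof}

The spaces $\cS_{\x}$ and $\cK_{\x}$ are dual to the fibers of sheaves of coinvariants on the configuration space. The spanning arguments above show that these sheaves are coherent, and (\ref{nabla}) gives them flat connections. They are therefore vector bundles. Consequently, evaluation at any one configuration identifies $\cS$ with $\cS_{\x}$ and $\cK$ with $\cK_{\x}$.

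We now collapse the points. Sending all $x_i$ to the origin is the same as viewing the configuration from far away, so we keep $\x$ fixed and filter by behavior at infinity. Let $M_i=P(V_i)$ be Weyl modules, and let $V=\bigotimes_iV_i$ with the diagonal action of $\g$. For $d\in\frac12\Z$, we let $\cG^d\subset\bB$ be the span of the vectors
\begin{equation}\label{filtration}
A^1[u_1]\dotsm A^p[u_p]\,v\qquad\text{with}\qquad\sum_{l=1}^p(\Delta_l-1-\deg u_l)+(\text{weight of }v)\geq d .
\end{equation}
Here, $v\in V$, $u_l\in\mathcal{O}$, and $A^l$ is a generator of weight $\Delta_l$. We give $\bT\subset\bB$ the induced filtration. The next lemma says that $n$ reduced Weyl modules collapse onto the reduction of the single Weyl module $P(V)$.

\begin{lem}\label{collapselem}
For every $t\neq0$, there is an isomorphism of complexes $\gr\bB\cong B(V)$, taking filtration degree to weight, with the following properties.
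\begin{enumerate}
\item If $a\in B$ has weight $\Delta$ and $u=\xi z^m+O(z^{m-1})$ at infinity, then $a[u]$ maps $\cG^d$ into $\cG^{d+\Delta-1-m}$ and induces $\xi a_{(m)}$.
\item The map $\Pi$ sends $\cG^d$ onto the part of $V$ with weight at least $d$. It induces the projection $\Pi_0:B(V)\to V$ along the monomials of positive length.
\item $\gr\bT=T(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the PBW theorem, the ordered products of the $A[p_s]$, applied to a basis of $V$, form a basis of $\bB$. We may reduce any vector (\ref{filtration}) to this basis with three operations. We expand each $u_l$ in the $p_s$ and $q_s$, we reorder with (\ref{comm}), and we use
\[
J^X[u]\,v=\sum_iu(x_i)X^{(i)}v,\qquad c^\alpha[u]\,v=\sigma_\alpha[u]\,v=0\qquad(u\text{ a polynomial},\ v\in V).
\]
None of these operations decreases the sum in (\ref{filtration}). Hence $\cG^d$ is spanned by the basis vectors for which this sum is at least $d$. Replacing $A[p_s]$ with $A_{(-s-1)}$ therefore identifies $\gr\bB$ with $B(V)$. Item 2 follows, because $\Pi$ vanishes on the basis vectors of positive length.

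By (\ref{comm}), the operators that the $A[u]$ induce on $\gr\bB$ obey the commutation relations of the modes $A_{(m)}$. Those with $m\geq0$ act on $V$ as they do in $B(V)$. This proves item 1 for generators. Item 1 passes to derivatives by (\ref{comm}). It passes to normally ordered products by (\ref{normal}), whose leading part is the usual formula for $(a_{1(-1)}a_2)_{(m)}$. Thus it holds for all $a\in B$. Furthermore,
\[
\big[Q,a[u]\big]=(Qa)[u],\qquad Qv=\sum_{i,\alpha}c^\alpha\big[(z-x_i)^{-1}\big]\,e_\alpha^{(i)}v\quad(v\in V),
\]
so $Q$ preserves the filtration and induces the differential of $B(V)$.

It remains to prove item 3. The inclusion $\gr\bT\subset T(V)$ is clear. For the reverse inclusion, we take $d$ greater than all weights of $V$, and we let $Z$ be the space of degree-zero cocycles in the finite-dimensional complex $\bB/\cG^d$. By lemma \ref{onelem}, the associated graded complex has cohomology only in degree zero. Hence $\gr Z$ is the part of $T(V)$ with weight less than $d$. It suffices to show that the image $Z'$ of $\bT$ in $Z$ is all of $Z$.

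The operators of $\m$ preserve $Z$ and $Z'$, and they raise the filtration degree by at least one. By item 1, $\gr(\m Z)$ contains each vector $a_{(-1)}\tau$ of weight less than $d$, with $a\in\W_+$ and $\tau\in T(V)$. Lemma \ref{onelem} then gives $\dim Z/\m Z\leq\dim V$.

On the other hand, $\Pi$ vanishes on $\cG^d$ by item 2, and on $\m\bB$ by part 1 of the proof of lemma \ref{kzlem}. Thus it induces a map $Z/\m Z\to V$. By part 2 of that proof, this map sends the image of $Z'$ onto $V$. Comparing dimensions, we find $Z=Z'+\m Z$. Iteration gives $Z=Z'+\m^lZ$ for every $l$, and $\m^lZ=0$ for large $l$. Hence $Z=Z'$.
\end{proof}

\subsection{The exceptional levels}\label{exceptional}

\begin{lem}\label{sigmalem}
The set $\Sigma$ has properties \ref{s1} and \ref{s2} of theorem \ref{main}.
\end{lem}

\begin{proof}
We prove the two properties in turn.
\begin{enumerate}
\item Let $F$ be a nonzero one-point block of $T(V_\mu)$ with $\mu\neq0$. By lemma \ref{kzlem}, $F=\psi\circ\Pi$ for some nonzero $\psi\in V_\mu^*$. By (\ref{ward}), $F$ vanishes on the images of $L_{-1}$ and $L_0$. The translation formula shows that $L_{-1}$ preserves the kernel of $\Pi$, so (\ref{Lminus}) gives $t\,\Pi\circ L_{-1}=-f\circ\Pi$. With (\ref{L0}), we obtain
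\[
\psi\circ f=0,\qquad\psi\circ\left(\frac{C_\mu}{2t}-\frac h2\right)=0 .
\]
Thus $j:=C_\mu/2t$ is an eigenvalue of $h/2$ on $V_\mu/fV_\mu$. That is, it is the spin of a simple $(e,h,f)$-submodule. It is nonzero because $C_\mu>0$.

We may take $h$ dominant, and then the simple roots take values at most two on $h$. With $\rho^\vee$ the half sum of the positive coroots, this gives $j\leq\mu(\rho^\vee)\leq r(\mu,\rho)$. Hence
\begin{equation}\label{bound}
t\geq\frac1r+\frac{(\mu,\mu)}{2r(\mu,\rho)} .
\end{equation}
The right side tends to infinity with $\mu$, so property \ref{s1} follows.

\item Let $f$ be principal. Suppose that $t\in\Sigma$, so that $t>0$, but that
\begin{equation}\label{nondeg}
\frac{2mt}{(\alpha,\alpha)}\notin\Z\qquad\text{for all positive roots $\alpha$ and $1\leq m\leq\hgt\alpha$.}
\end{equation}
For weights of level $k$ with integral finite part, (\ref{nondeg}) is the non-degeneracy condition of \cite{fkw}. Under this condition, Arakawa \cite[section 8]{ara07} proves that $H(L_k(\nu))$ is the simple highest-weight $\W$-module labeled by the Weyl group orbit of $\nu+\rho-t\rho^\vee$. Distinct orbits label non-isomorphic modules.

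Let $F$ be a nonzero one-point block of $H(P(V_\mu))$, with $\mu\neq0$ in the root lattice. Let $M$ be the quotient of $P(V_\mu)$ by the sum of all submodules on whose reductions $F$ vanishes. By (F2), $F$ descends to $H(M)$, and it is nonzero on the reduction of every nonzero submodule of $M$.

A singular vector of $M$ with $\g$-weight $\nu$ has Sugawara weight $C_\nu/2t\geq C_\mu/2t$, so $\nu\neq0$. It generates a quotient of $P(V_\nu)$, so $T(V_\nu)$ has a nonzero one-point block. By (\ref{bound}), only finitely many $\nu$ occur. A singular vector with $C_\nu$ maximal generates a simple module, because a proper nonzero submodule would contain a singular vector of greater Sugawara weight. Thus $H(L_k(\nu))$ has a nonzero one-point block for some $\nu\neq0$ in the root lattice.

By (\ref{ward}) and (F1), this block vanishes on the image of each mode of $\W_+$ that raises or preserves the weight. It is therefore nonzero on the highest-weight vector, and the weight-preserving modes of $\W_+$ annihilate that vector. They also annihilate the vacuum, so $H(L_k(\nu))\cong H(L_k(0))$. With $y:=t\rho^\vee$, we conclude that
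\[
w(\rho-y)=\nu+\rho-y
\]
for some $w$ in the Weyl group. Then $y-wy$ lies in the root lattice, so an element of the affine Weyl group with linear part $w$ fixes $y$. The stabilizer of $y$ in that group is generated by reflections in the hyperplanes $\langle\,\cdot\,,\alpha^\vee\rangle\in\Z$ that contain $y$. There are no such hyperplanes, by (\ref{nondeg}) with $m=\hgt\alpha$. Hence $w=1$ and $\nu=0$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\section{Proof of theorem \ref{main}}\label{proof}

Lemma \ref{sigmalem} gives the two properties of $\Sigma$. In this section, we construct the isomorphism and prove the remaining claims.

\begin{proof}[Proof of theorem \ref{main}]
By lemmas \ref{wardlem} and \ref{kzlem}, we may regard $\cS_{\x}$ as a subspace of $\cA_{\x}$. For $\varphi\in\cA_{\x}$, let $\varphi_0$ be the functional that agrees with $\varphi$ on the kernel of the diagonal action of $h$ on $\bM$ and vanishes on the other eigenspaces. The map $\varphi\mapsto\varphi_0$ is natural in the $M_i$. It respects (\ref{flat}), because the Sugawara operators commute with $h$. We show that it is an isomorphism $\cS_{\x}\to\cK_{\x}$ for $t\notin\Sigma$.

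For standard modules, we write $\psi$ and $\psi_0$ for the restrictions of $\varphi$ and $\varphi_0$ to $E$. Restriction also identifies $\cK_{\x}$ with $(E^*)^\g$. We consider the condition
\begin{equation}\label{star}
\text{$\psi$ vanishes on the negative eigenspaces of $h$, and $\psi_0$ is $\g$-invariant.}
\end{equation}
If $\deg u_l\leq-1$ for each $l$, then
\[
\varphi\big(X_1[u_1]\dotsm X_p[u_p]\,v\big)=(-1)^p\,\psi(v)\prod_{l=1}^p(f,X_l)\,\one[u_l].
\]
Suppose that (\ref{star}) holds and that $v$ and the $X_l$ are $h$-eigenvectors. If this value is nonzero, then every $X_l$ lies in $\g_1$, and the argument of $\varphi$ has $h$-eigenvalue at least $2p$. Thus (\ref{star}) implies that $\varphi$ vanishes on the negative eigenspaces of $h$ in $\bM$ and that $\varphi_0\in\cK_{\x}$. The converse follows by restriction to $E$.

\begin{enumerate}
\item\label{p1} \emph{Weyl modules: injectivity.} Suppose that $M_i=P(V_i)$ and $t\notin\Sigma$. If a nonzero functional on $\bT$ vanishes on $\bT\cap\cG^d$ for large $d$, then we call the greatest $d$ for which it does not vanish its \emph{order}. By lemma \ref{collapselem}, it induces a nonzero functional on the part of $T(V)$ with that weight. We extend this by zero and call it the \emph{leading term}.

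Let $F=\psi\circ\Pi\in\cS_{\x}$ be nonzero, and let $\psi_d$ be the component of $\psi$ on the greatest weight $d$ where it is nonzero. By items 2 and 3 of lemma \ref{collapselem} and by lemma \ref{onelem}, $F$ has order $d$ and leading term $\psi_d\circ\Pi_0$.

We claim that this leading term is a one-point block. Let $a$ be quasi-primary of weight $\Delta>0$, let $m\leq2\Delta-2$, and let $\tau\in T(V)$ have weight $d':=d-(\Delta-1-m)$. By item 3 of lemma \ref{collapselem}, $\tau$ is the class of some $\widehat\tau\in\bT\cap\cG^{d'}$. With $u=(z-x_1)^m$, item 1 of that lemma and (\ref{ward}) give
\[
\psi_d\circ\Pi_0\,(a_{(m)}\tau)=F(a[u]\,\widehat\tau)=0 ,
\]
as claimed.

Now $T(V)$ is a direct sum of modules $T(V_\mu)$, and each $\mu$ lies in the root lattice by neutrality. Because $t\notin\Sigma$, the functional $\psi_d$ vanishes on every summand with $\mu\neq0$. Hence it is $\g$-invariant, and $d=0$. We conclude that (\ref{star}) holds on $\cS_{\x}$ and that $\varphi\mapsto\varphi_0$ is injective there. In particular, $\dim\cS_{\x}\leq\dim V^\g$.

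\item\label{p2} \emph{Weyl modules: surjectivity for $t\notin\mathbb{Q}$.} Such $t$ is not in $\Sigma$, by lemma \ref{sigmalem}. For $a\in\W$ of weight $\Delta$, (\ref{comm}) gives
\[
\big[L[z],a[u]\big]=a\big[(\Delta-1)u-z\partial_zu\big].
\]
Hence the dilation operator $L[z]$ acts on $\bT/\m\bT\cong V$ and on its dual $\cR_{\x}$. By lemma \ref{collapselem}, it preserves the filtration and induces $L_0$ on $T(V)$. Its eigenvalues are therefore the numbers $d+C_\mu/2t$ of (\ref{L0}). Such a number is rational only if $\mu=0$. It follows that the generalized kernel of $L[z]$ in $\cR_{\x}$ has dimension $\dim V^\g$. It also follows that each nonzero $F$ in this generalized kernel has order zero, with a leading term supported on the summands $T(\C)=\W$.

For such $F$, we set $F':=F\circ L[z^2]$. Since $[L[z],L[z^2]]=-L[z^2]$, the functional $F'$ lies in the generalized eigenspace of $L[z]$ with eigenvalue one. By lemma \ref{collapselem}, it vanishes on $\bT\cap\cG^d$ for $d>1$. In weight one, it induces the leading term of $F$ composed with $L_1$, and this is zero by (F1).

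If $F'$ were nonzero, then it would have some order $d<1$. Its leading term would be a generalized eigenfunctional of $L_0$ with eigenvalue one. This requires $d+C_\mu/2t=1$ for some $\mu$, which is impossible. Thus $F'=0$, and $F\in\cS_{\x}$ by lemma \ref{wardlem}. With step \ref{p1}, this proves that $\cS_{\x}\to\cK_{\x}$ is an isomorphism for Weyl modules and $t\notin\mathbb{Q}$.

\item\label{p3} \emph{Standard modules.} Let $M_i=P(E_i)$. We fix $\x$ and the $E_i$, let $t$ vary, and write $\cS(t)\subset E^*$ for the space of blocks.

Each $P(E_i)$ has a finite filtration with Weyl quotients. For $t\notin\mathbb{Q}$, it is a direct sum of Weyl modules. Indeed, the difference between the Sugawara operator $L_0$ and the degree operator commutes with $\widehat\g$. Its eigenvalue on a Weyl quotient with top $V_\mu$ in degree $l$ is $C_\mu/2t-l$, which determines $l$. Each generalized eigenspace thus has all of its tops in one degree, so it is a Weyl module. Steps \ref{p1} and \ref{p2} then show that, for $t\notin\mathbb{Q}$, the space $\cS(t)$ has dimension $\dim E^\g$ and satisfies (\ref{star}).

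By lemma \ref{wardlem}, $\psi\in\cS(t)$ if and only if $\psi(\Pi\,L[z^2]\,\tau)=0$ for all $\tau\in\bT$. In PBW bases, the matrix entries of $Q$, $\Pi$, and $L[z^2]$ are Laurent polynomials in $t$. By lemma \ref{onelem}, $Q$ has constant rank on each weight space of $B(E_i)$. Hence each $\tau$ at a level $t_0\neq0$ extends to a continuous family of cocycles near $t_0$. Consequently, any limit of elements of $\cS(t)$ as $t\to t_0$ lies in $\cS(t_0)$.

We choose $t_l\notin\mathbb{Q}$ tending to $t_0$ such that $\cS(t_l)$ converges in the Grassmannian of $E^*$. The limit is a subspace of $\cS(t_0)$ of dimension $\dim E^\g$, and it satisfies the closed condition (\ref{star}). This proves the inequality claimed for $t_0\in\Sigma$.

Now let $t_0\notin\Sigma$. By (F2), an exact sequence $0\to M'\to M\to M''\to0$ in one factor gives an exact sequence
\[
0\to\cS_{\x}(M'')\to\cS_{\x}(M)\to\cS_{\x}(M').
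\]
We apply this along the Weyl filtrations and use step \ref{p1}. We find that $\dim\cS(t_0)\leq\dim E^\g$ and, by naturality, that $\varphi\mapsto\varphi_0$ is injective on $\cS(t_0)$. Thus $\cS(t_0)$ equals the limit subspace and satisfies (\ref{star}). It therefore maps injectively into $\cK_{\x}$, which has the same dimension.

\item \emph{General modules.} Let $t\notin\Sigma$, and assume that each $M_i$ is nonzero. We write $M_i=P_i/K_i$ as in part 3 of the proof of lemma \ref{kzlem}. By neutrality, the weights of $M_i$ lie in one coset of the root lattice, and we choose $P_i$ and each $P'$ with weights in that coset. For both $\cS_{\x}$ and $\cK_{\x}$, the space attached to $(M_1,\ldots,M_n)$ is the subspace of that attached to $(P_1,\ldots,P_n)$ on which all of the pullbacks vanish. The isomorphisms of step \ref{p3} commute with pullbacks, so they match these subspaces.
\end{enumerate}

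Finally, $\cS_{\x}$ and $\cK_{\x}$ form algebraic subbundles of the trivial bundle with fiber $E^*$, and our map is the restriction of the constant map $\psi\mapsto\psi_0$. It is therefore an isomorphism of algebraic vector bundles with flat connection, and $\cS\cong\cK$.
\end{proof}

Known results on the KZ system now transfer to the null-state equations.

\begin{cor}\label{cor}
Suppose that $M_1,\ldots,M_n$ are neutral.
\begin{enumerate}
\item For Weyl modules and every $t\neq0$, the system (\ref{ward}, \ref{flat}) has regular singularities. Thus all of its solutions have power-law growth.
\item For Weyl modules and $t\notin\mathbb{Q}$, the monodromy of $\cS$ is the $R$-matrix representation of the pure braid group on the invariants of the corresponding quantum group modules.
\item Let $f$ be principal, and let $t$ satisfy (\ref{nondeg}), as the levels of the minimal models do \cite{fkw,ara15b}. Then the conformal blocks of the simple $\W$-modules $H(L_k(\lambda_i))$ and those of the simple affine modules $M_i=L_k(\lambda_i)$ form isomorphic flat bundles.
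\end{enumerate}
\end{cor}

\begin{proof}
The system (\ref{kzf}) is triangular with respect to the eigenvalues of $h$, and its diagonal blocks are KZ systems. Extensions and subobjects of regular connections are regular \cite{deligne}, so item 1 follows from lemma \ref{kzlem}. Item 2 follows from theorem \ref{main} and the Drinfeld--Kohno theorem \cite{efk}. Item 3 is theorem \ref{main} with property \ref{s2} of $\Sigma$.
\end{proof}

\section{Summary}

We have determined the genus-zero conformal blocks of every $W$-algebra $\W^k(\g,f)$ with neutral insertions reduced from the Kazhdan--Lusztig category. Outside a discrete set of positive rational values of $k+h^\vee$, they agree with the affine conformal blocks as a flat bundle (theorem \ref{main}). The Catalan number of \cite{fk1,fk2,fk3} is the case of $\mathfrak{sl}_2$ and its two-dimensional module.

Two steps of the proof hold at every non-critical level. Lemma \ref{kzlem} replaces the null-state equations, whose explicit form is complicated in higher rank, with the first-order system (\ref{kzf}). Lemma \ref{collapselem} shows that reduction commutes with the simultaneous collapse of all points. Together, they reduce the question for any number of points to the question for one point, which lemma \ref{sigmalem} addresses.

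We have not found $\Sigma$ exactly, nor the dimension of $\cS$ at its points. We have also not treated the degenerate fields of \cite{af} that carry both a weight and a coweight. Finally, we do not know whether $\cS$ has, in general, a basis of positive solutions like the connectivity weights of \cite{fk4}. For $\mathfrak{sl}_3$, such a basis would be the natural candidate for the connection probabilities of web models \cite{llr}.

\begin{thebibliography}{99}
\bibitem{fk1} S.~M. Flores and P. Kleban, \emph{A solution space for a system of null-state partial differential equations I}, Commun. Math. Phys. \textbf{333} (2015).
\bibitem{fk2} S.~M. Flores and P. Kleban, \emph{A solution space for a system of null-state partial differential equations II}, Commun. Math. Phys. \textbf{333} (2015); arXiv:1404.0035.
\bibitem{fk3} S.~M. Flores and P. Kleban, \emph{A solution space for a system of null-state partial differential equations III}, Commun. Math. Phys. \textbf{333} (2015).
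\bibitem{fk4} S.~M. Flores and P. Kleban, \emph{A solution space for a system of null-state partial differential equations IV}, Commun. Math. Phys. \textbf{333} (2015).
\bibitem{bpz} A.~A. Belavin, A.~M. Polyakov, and A.~B. Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nucl. Phys. B \textbf{241} (1984).
\bibitem{dub} J. Dub\'edat, \emph{Commutation relations for Schramm--Loewner evolutions}, Commun. Pure Appl. Math. \textbf{60} (2007).
\bibitem{fl} V.~A. Fateev and S.~L. Lukyanov, \emph{The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry}, Int. J. Mod. Phys. A \textbf{3} (1988).
\bibitem{ff} B. Feigin and E. Frenkel, \emph{Quantization of the Drinfeld--Sokolov reduction}, Phys. Lett. B \textbf{246} (1990).
\bibitem{krw} V. Kac, S.-S. Roan, and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Commun. Math. Phys. \textbf{241} (2003).
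\bibitem{kz} V.~G. Knizhnik and A.~B. Zamolodchikov, \emph{Current algebra and Wess--Zumino model in two dimensions}, Nucl. Phys. B \textbf{247} (1984).
\bibitem{efk} P. Etingof, I. Frenkel, and A. Kirillov, Jr., \emph{Lectures on Representation Theory and Knizhnik--Zamolodchikov Equations}, Amer. Math. Soc. (1998).
\bibitem{kp} K. Kyt\"ol\"a and E. Peltola, \emph{Conformally covariant boundary correlation functions with a quantum group}, J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem{chw} M. Chen, C. Huang, and H. Wu, \emph{Classification of commutation relation for multi-chordal SLE}, arXiv:2610.04362.
\bibitem{my} R. McRae and J. Yang, \emph{The non-semisimple Kazhdan--Lusztig category for affine $\mathfrak{sl}_2$ at admissible levels}, Proc. London Math. Soc. (2025).
\bibitem{llr} A. Lafay, I. Le, and J. Roussillon, \emph{Degenerate conformal blocks for the $W_3$ algebra at $c=2$ and connection probabilities in the triple dimer model}, arXiv:2402.12013.
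\bibitem{fkw} E. Frenkel, V. Kac, and M. Wakimoto, \emph{Characters and fusion rules for $W$-algebras via quantized Drinfeld--Sokolov reduction}, Commun. Math. Phys. \textbf{147} (1992).
\bibitem{afo} M. Aganagic, E. Frenkel, and A. Okounkov, \emph{Quantum $q$-Langlands correspondence}, Trans. Moscow Math. Soc. \textbf{79} (2018).
\bibitem{cdn} T. Creutzig, G. Dhillon, and S. Nakatsuka, \emph{The Kazhdan--Lusztig category of $W$-algebras of simply-laced Lie algebras at irrational levels}, preprint (2026).
\bibitem{fgpp} P. Furlan, A.~Ch. Ganchev, R. Paunov, and V.~B. Petkova, \emph{Solutions of the Knizhnik--Zamolodchikov equation with rational isospins and the reduction to the minimal models}, Nucl. Phys. B \textbf{394} (1993).
\bibitem{fmtv} G. Felder, Y. Markov, V. Tarasov, and A. Varchenko, \emph{Differential equations compatible with KZ equations}, Math. Phys. Anal. Geom. \textbf{3} (2000).
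\bibitem{ffr} B. Feigin, E. Frenkel, and L. Rybnikov, \emph{Opers with irregular singularity and spectra of the shift of argument subalgebra}, Duke Math. J. \textbf{155} (2010).
\bibitem{nahm} W. Nahm, \emph{Quasi-rational fusion products}, Int. J. Mod.\ Phys. B \textbf{8} (1994).
\bibitem{floktev} B. Feigin and S. Loktev, \emph{On generalized Kostka polynomials and the quantum Verlinde rule}, Amer. Math. Soc. Transl. Ser. 2 \textbf{194} (1999).
\bibitem{ara15} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015).
\bibitem{ara15b} T. Arakawa, \emph{Rationality of $W$-algebras: principal nilpotent cases}, Ann. of Math. \textbf{182} (2015).
\bibitem{kw} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004).
\bibitem{fbz} E. Frenkel and D. Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc. (2004).
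\bibitem{af} T. Arakawa and E. Frenkel, \emph{Quantum Langlands duality of representations of $W$-algebras}, Compos. Math. \textbf{155} (2019).
\bibitem{ara07} T. Arakawa, \emph{Representation theory of $W$-algebras}, Invent. Math. \textbf{169} (2007).
\bibitem{deligne} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer (1970).
\end{thebibliography}

\end{document}
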